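\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Universal bounds in high dimensions]{Universal bounds for all consecutive eigenvalue ratios of a power of the Laplace operator in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{eigenvalues, polyharmonic operator, clamped plate, Payne--P\'olya--Weinberger conjecture, universal inequalities, Clifford algebra, Airy function}
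\subjclass[2020]{35P15, 35J40}

\begin{abstract}
We prove an abstract bound for the gap between two consecutive eigenvalues, in which the orthogonality conditions are enforced by an index argument with Clifford matrices. We apply it to the Dirichlet problem for $(-\Delta)^l$. For each $l$, the supremum of $\lambda_{k+1}/\lambda_k$ over all bounded open subsets of $\R^n$ and all $k$ is
$1+4l/n-l\theta\,(4/n)^{5/3}$, where $0.65-o(1)\le\theta\le0.78$ as $n\to\infty$. For the Laplacian in high dimensions, this covers five sixths of the distance between the classical bound and the Payne--P\'olya--Weinberger conjecture, uniformly in $k$. For $l\ge2$, it gives $\lambda_{k+1}<(1+4l/n)\lambda_k$ when $n$ is large. For $k=1$ we find the exact limit of $\theta$, which is the same for every $l$ and is that of the ball.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $l\ge1$ and a nonempty bounded open set $\Omega\subset\R^n$. We study the eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$ of
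\begin{equation}\label{pol}
\begin{cases}
(-\Delta)^lu=\lambda u\quad\text{in }\Omega,\\
u\in H^l_0(\Omega).
\end{cases}
\end{equation}
Our subject is the best universal constant
\[
K_l(n)=\sup_{\Omega}\ \sup_{k\ge1}\ \frac{\lambda_{k+1}(\Omega)}{\lambda_k(\Omega)}.
\]
We first recall what is known about it.

For $l=1$, Payne, P\'olya and Weinberger \cite{PPW} (PPW below) in the plane, and Thompson \cite{Th} in any dimension, obtained
\begin{equation}\label{ppw}
K_1(n)\le1+\frac4n .
\end{equation}
The PPW conjecture asserts that $K_1(n)$ is the value of $\lambda_2/\lambda_1$ for a ball. Ashbaugh and Benguria proved the conjectured bound for $k=1$ \cite{AB1} and for $k=2,3$ \cite{AB2}. The case $k=4$ was settled recently by Song and Zhang \cite{SZ} and by Shi \cite{Shi}. Huang, Song, Zhou and Zou \cite{HSZZ} then proved the conjecture for every $k$ when $n=2$. For $n\ge3$, we know of no bound in the literature that is valid for every $k$ and improves \eqref{ppw}.

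For $l=2$, problem \eqref{pol} describes the clamped plate, and the method of \cite{PPW} gives $K_2(n)\le1+8(n+2)/n^2$. Here even the ratio $\lambda_2/\lambda_1$ need not be maximized by the ball \cite{DSZ}.

For any $l$, Cheng, Ichikawa and Mametsuka \cite{CIM} proved the inequality of Yang type
\begin{equation}\label{yang}
\sum_{i=1}^k(\lambda_{k+1}-\lambda_i)^2\le\frac{4l(n+2l-2)}{n^2}\sum_{i=1}^k(\lambda_{k+1}-\lambda_i)\lambda_i .
\end{equation}
Ilias and Makhoul \cite{IM} derived it, together with its predecessors, from a single abstract commutator formula. It implies
\begin{equation}\label{old}
K_l(n)\le1+\frac{4l}{n}+\frac{8l(l-1)}{n^2}.
\end{equation}
By Weyl's law, the constant in \eqref{yang} cannot be taken smaller than $4l/n$. For $l=2$ it is conjectured that $8/n$ is admissible (see \cite{CW}). This would give $K_2(n)\le1+8/n$.

The purpose of this paper is to determine the sign and the order of the true correction to $1+4l/n$. Denote by $-\alpha_1>-\alpha_2$ the first two zeros of the Airy function $\Ai$, so that $\alpha_1=2.3381\ldots$

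\begin{theorem}\label{main}
Fix $l\ge1$ and define $\theta_l(n)$ by
\[
K_l(n)=1+\frac{4l}n-l\,\theta_l(n)\Big(\frac4n\Big)^{5/3}.
\]
Then
\[
0.65\le\liminf_{n\to\infty}\theta_l(n)\le\limsup_{n\to\infty}\theta_l(n)\le\frac{\alpha_1}3=0.7793\ldots
\]
\end{theorem}

\begin{corollary}\label{cor}
For each $l$ there is $n_0(l)$ with the following property. If $n\ge n_0(l)$, then for every bounded open $\Omega\subset\R^n$ and every $k\ge1$,
\[
\frac{\lambda_{k+1}}{\lambda_k}\le1+\frac{4l}{n}-\frac{6l}{n^{5/3}} .
\]
\end{corollary}

The corollary follows because $0.65\cdot4^{5/3}>6$. For the first ratio we obtain the exact coefficient.

\begin{theorem}\label{first}
Fix $l\ge1$. As $n\to\infty$, both $\sup_\Omega\lambda_2/\lambda_1$ and the value of $\lambda_2/\lambda_1$ for a ball are equal to
\[
1+\frac{4l}n-l\Big(\frac{\alpha_1}3+o(1)\Big)\Big(\frac4n\Big)^{5/3}.
\]
\end{theorem}

For $l=1$, Theorem \ref{first} follows from \cite{AB1}, and the PPW conjecture predicts $\theta_1(n)\to\alpha_1/3$. Since $0.65>\frac56\cdot\frac{\alpha_1}3$, Theorem \ref{main} achieves more than five sixths of the predicted improvement on \eqref{ppw}, for all $k$ at once. For $l=2$, Corollary \ref{cor} proves in high dimensions the ratio bound predicted by the $8/n$ conjecture. Theorem \ref{first} shows that, for every $l$, the ball maximizes $\lambda_2/\lambda_1$ up to an error $o(n^{-5/3})$.

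These results fall short of the two conjectures. We do not prove the PPW conjecture for $n\ge3$, we do not prove \eqref{yang} with the constant $4l/n$, and we do not compute $n_0(l)$.

Our trial function is a vector of eigenfunctions multiplied by a unitary matrix with a point singularity. The closest earlier work is \cite{HSZZ}, where the multiplier is $g(r)e^{i\vartheta}$ and its center is found from the winding number of a determinant. Lemma \ref{center} is an $n$-dimensional version of that argument. The same topological mechanism underlies the bounds of Vafa and Witten \cite{VW} and Loring's Clifford spectrum \cite{Lo}. In place of Chiti's comparison theorem \cite{Ch} we use a weighted energy identity, which for $l=1$ is related to the remainder identities of \cite{LTZ,SZ}. No rearrangement or maximum principle is needed, and so all orders $l$ can be treated together.

Section \ref{abs} contains the abstract inequality. Section \ref{app} proves the upper bounds in Theorems \ref{main} and \ref{first}, and Section \ref{ball} proves the lower bounds.

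\section{The abstract formulation}\label{abs}

We start with the multipliers used in the construction.

\begin{definition}
Let $n\ge2$, and let $d=2p+1$ be the odd element of $\{n,n+1\}$. Put $N=2^p$. Fix Hermitian $N\times N$ matrices $\Gamma_1,\dots,\Gamma_d$ such that
\[
\Gamma_i\Gamma_j+\Gamma_j\Gamma_i=2\delta_{ij}I,\qquad \Gamma_1\cdots\Gamma_d\ \text{is a multiple of }I .
\]
(The usual tensor products of Pauli matrices have these properties.) The \emph{vortex} centered at $y\in\R^n$ is
\[
U_y(x)=\sum_{j=1}^n\frac{x_j-y_j}{|x-y|}\,\Gamma_j .
\]
It is Hermitian and satisfies $U_y(x)^2=I$.
\end{definition}

Operators and forms on $L^2(\Omega)$ act on $\C^N$-valued functions component by component.

\begin{theorem}\label{abstract}
Let $A\ge0$ be a self-adjoint operator in $L^2(\Omega)$ with discrete spectrum $\lambda_1\le\lambda_2\le\cdots$, orthonormal eigenfunctions $u_i$ and quadratic form $q$. Assume that multiplication by each $(x_j-y_j)/|x-y|$ preserves the form domain. Let $k\ge1$ and $E=\operatorname{span}\{u_1,\dots,u_k\}$.

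Then there are $y\in\R^n$ and $\psi\in E\otimes\C^N$, with $\|\psi\|=1$, such that
\begin{equation}\label{absineq}
\begin{split}
\lambda_{k+1}-\lambda_k\le{}& q(U_y\psi)-q(\psi)\\
&-\re\big[q(\psi,W\psi)-\lambda_k\langle\psi,W\psi\rangle\big]+\tfrac14\lambda_k\|W\|_\infty^2
\end{split}
\end{equation}
for every bounded real function $W$ that preserves the form domain.
\end{theorem}

The proof rests on the following lemma.

\begin{lemma}\label{center}
Let $E\subset L^2(\Omega)$ be a subspace of finite dimension $k\ge1$. There are $y\in\R^n$ and a nonzero $\psi\in E\otimes\C^N$ such that $U_y\psi$ is orthogonal to $E\otimes\C^N$.
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto $E\otimes\C^N$. The Hermitian operator $M(y)=PU_yP$ on this space is continuous in $y$, by dominated convergence. Suppose that it is invertible for every $y$.

For $z\in\R^d$, let $y$ consist of the first $n$ coordinates of $z$. If $d=n$, put $\widetilde M(z)=M(y)$. If $d=n+1$, put $\widetilde M(z)=M(y)-z_d\Gamma_d$; then $\widetilde M^2=M^2+z_d^2$. In both cases $\widetilde M$ is invertible everywhere.

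Let $Z(z)=-\sum_{j=1}^dz_j\Gamma_j$, and choose $L$ with $|x|\le L$ on $\Omega$. The anticommutation relations give
\[
\widetilde MZ+Z\widetilde M=2P\,\frac{(y-x)\cdot y}{|x-y|}\,P+2z_d^2\ \ge\ 2\big(|y|-2L+z_d^2\big),
\]
where the terms $z_d^2$ are omitted if $d=n$. This is positive definite for large $|z|$. For such $z$, every convex combination of $\widetilde M$ and $Z$ has a positive definite anticommutator with $Z$, and is therefore invertible. By a cut-off and a mollification, we obtain a smooth family of invertible Hermitian operators on $\R^d$ that equals $Z$ outside a compact set.

Let $S(z)$ be the sign of this family. It is smooth and $S^2=I$, so $S\,dS=-dS\,S$. The form $\varpi=\tr\big(S\,(dS)^{2p}\big)$ is closed, because
\[
d\varpi=\tr\big(S^2(dS)^{2p+1}\big)=-\tr\big(S(dS)^{2p+1}S\big)=-d\varpi .
\]
By Stokes' theorem its integral over a large sphere vanishes.

On that sphere $S=Z/|z|$. For every positively oriented orthonormal frame $(e_j)$ of $\R^d$ we have $(\Gamma\cdot e_1)\cdots(\Gamma\cdot e_d)=\Gamma_1\cdots\Gamma_d$. Hence $\varpi$ is $\pm k\,(2p)!\,\tr(\Gamma_1\cdots\Gamma_d)$ times the solid angle form. This constant is not zero, which is a contradiction.
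\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}]
Take $y$ and a normalized $\psi$ from Lemma \ref{center}. Since $\|U_y\psi\|=1$, the Rayleigh--Ritz principle gives $\lambda_{k+1}\le q(U_y\psi)$. With $\zeta=(\lambda_k-A)\psi$, this reads
\[
\lambda_{k+1}-\lambda_k\le q(U_y\psi)-q(\psi)-\langle\zeta,\psi\rangle .
\]
On $E$ we have $0\le\lambda_k-A\le\lambda_k$, so $\|\zeta\|^2\le\lambda_k\langle\zeta,\psi\rangle$. It follows that
\[
\re\big[q(\psi,W\psi)-\lambda_k\langle\psi,W\psi\rangle\big]=-\re\langle\zeta,W\psi\rangle
\le\langle\zeta,\psi\rangle+\tfrac14\lambda_k\|W\|_\infty^2 .
\]
The two inequalities together give \eqref{absineq}.
\end{proof}

\begin{remark}
Inequality \eqref{absineq} involves one vector and one center, whatever the value of $k$. This is why the bounds below are uniform in $k$.
\end{remark}

\section{Application to the polyharmonic operators}\label{app}

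From now on $n>2l$ and $\nu=n/2-1$. We take $q(u)=\int|\xi|^{2l}|\hat u|^2d\xi$ on $H^l_0(\Omega)$, with functions extended by zero. By Hardy's inequalities, multiplication by $(x_j-y_j)/|x-y|$ is bounded on $H^l(\R^n)$, and $C_c^\infty(\Omega\setminus\{y\})$ is dense in $H^l_0(\Omega)$. So Theorem \ref{abstract} applies.

We treat two cases together, distinguished by a parameter $\beta$. The value $\beta=1$ corresponds to arbitrary $k$, and $\beta=0$ to $k=1$.

\subsection{Reduction to one variable}

Write $x=r\vartheta$ with $r=e^t$ and $|\vartheta|=1$, and let $D=-i\,d/dt$. Let $Y$ be a normalized spherical harmonic of degree $j$, and put $\mu=\nu+j$. Then
\[
-\Delta(r^aY)=\big(\mu^2-(a+\nu)^2\big)r^{a-2}Y .
\]
Iterating this with $a=l-n/2+i\tau$ gives a classical formula (compare \cite{Ya}). For $u=r^{l-n/2}F(t)Y(\vartheta)$,
\begin{equation}\label{mellin}
\|u\|^2=\int e^{2lt}|F|^2dt,\qquad q(u)=\langle P_\mu(D)F,F\rangle,
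\end{equation}
where
\[
P_\mu(\tau)=\prod_{i=0}^{l-1}\big((\mu+l-1-2i)^2+\tau^2\big).
\]
Since $\nu>l-1$, the coefficients of $P_\mu$ are nondecreasing in $\mu\ge\nu$. Define
\[
Q^1_\mu=P_{\mu+1}-P_\mu,\qquad
Q^0_\mu=\frac{\mu+\nu}{2\mu}P_{\mu+1}+\frac{\mu-\nu}{2\mu}P_{\mu-1}-P_\mu .
\]

\begin{proposition}\label{reduction}
Let $\gamma\in\R$, and let $W$ be a real smooth function on $\R$ whose derivative has compact support. Suppose that, for all $\mu\in\{\nu,\nu+1,\dots\}$ and $F\in C_c^\infty(\R)$,
\begin{equation}\label{oned}
\langle Q^\beta_\mu(D)F,F\rangle\le\re\big\langle(P_\mu(D)-e^{2lt})F,WF\big\rangle+\gamma\int e^{2lt}|F|^2dt .
\end{equation}
Then
\[
\frac{\lambda_{k+1}}{\lambda_k}\le1+\gamma+\tfrac14\|W\|_\infty^2 .
\]
This holds for every $k$ if $\beta=1$, and for $k=1$ if $\beta=0$.
\end{proposition}

\begin{proof}
After a dilation and a translation, we may assume that $\lambda_k=1$ and that $y=0$ in Theorem \ref{abstract}. Write $U=U_0$, and regard $W$ as the function $W(\log|x|)$ on $\R^n$. It is enough to prove
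\begin{equation}\label{goal}
q(U\psi)-q(\psi)\le\re\big[q(\psi,W\psi)-\langle\psi,W\psi\rangle\big]+\gamma\|\psi\|^2 .
\end{equation}
By density we may take $\psi$ smooth with compact support in $\R^n\setminus\{0\}$.

\emph{The case $\beta=1$.} We recall the Fischer decomposition of spinor harmonics \cite{DSS}. Put $\mathcal D=\sum_{j\le n}\Gamma_j\partial_j$ and $\mathbf x=\sum_{j\le n}\Gamma_jx_j$. Then
\[
\mathcal D^2=\Delta,\qquad \mathcal D\mathbf x+\mathbf x\mathcal D=n+2x\cdot\nabla .
\]
Let $\mathcal M_j$ be the space of $\C^N$-valued homogeneous polynomials of degree $j$ annihilated by $\mathcal D$. They are harmonic. If $f\in\mathcal M_j$, then $\mathcal D(\mathbf xf)=(n+2j)f$, so $\mathbf xf$ is harmonic of degree $j+1$.

Conversely, let $Y$ be harmonic and homogeneous of degree $j\ge1$. Then $g=\mathcal DY/(n+2j-2)$ lies in $\mathcal M_{j-1}$, and $Y-\mathbf xg$ lies in $\mathcal M_j$. Moreover, for $f\in\mathcal M_j$ and $g\in\mathcal M_{j-1}$, the divergence theorem gives
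\[
\int_{|x|=1}\langle f,\mathbf xg\rangle=\int_{|x|<1}\big(\langle\mathcal Df,g\rangle+\langle f,\mathcal Dg\rangle\big)=0 .
\]
Thus $L^2(S^{n-1};\C^N)$ is the orthogonal sum of the spaces $\mathcal M_j$ and $U\mathcal M_j$, and $U$ interchanges them.

Consequently there is an orthonormal basis $(Y_a)$ of harmonics, of degrees $j_a$, such that $(UY_a)$ is an orthonormal basis of harmonics of degrees $j_a\pm1$. Expand $\psi=r^{l-n/2}\sum_aF_a(t)Y_a$, and put $\mu_a=\nu+j_a$. By \eqref{mellin} and the monotonicity of $P_\mu$,
\[
q(U\psi)-q(\psi)\le\sum_a\langle Q^1_{\mu_a}(D)F_a,F_a\rangle .
\]
Summing \eqref{oned} over $a$ gives \eqref{goal}.

\emph{The case $\beta=0$.} Here $k=1$, so $\psi=u\otimes v$ with $u$ real and $v$ a constant unit vector. The matrix $q(\vartheta_iu,\vartheta_ju)$ is real and symmetric. Hence $q(U\psi)=\sum_iq(\vartheta_iu)$.

Let $\Pi_j$ be the projection onto scalar harmonics of degree $j$. The operator $\sum_i\vartheta_i\Pi_{j'}\vartheta_i$ commutes with rotations, so it acts as a scalar on the harmonics of each degree $j$. This scalar vanishes unless $j'=j\pm1$, and the two remaining values add up to $1$. For a homogeneous harmonic polynomial $Y$ of degree $j$ we have
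\[
\Pi_{j-1}(\vartheta_iY)=\frac{\partial_iY}{2\mu},\qquad \int_{|x|=1}|\nabla Y|^2=2\mu j\int_{|x|=1}|Y|^2 .
\]
So the value for $j'=j-1$ is $(\mu-\nu)/(2\mu)$. Expanding $u$ in scalar harmonics, we find
\[
q(U\psi)-q(\psi)=\sum_a\langle Q^0_{\mu_a}(D)F_a,F_a\rangle ,
\]
and \eqref{goal} follows as before.
\end{proof}

\subsection{The choice of the weight}

After rescaling, \eqref{oned} will lead to the form
\[
\mathcal Q_\omega(f)=\int_\R\Big(\omega|f'|^2+\big((2-\omega)s-\tfrac12\omega''\big)|f|^2\Big)ds .
\]
We shall twice use the following localization formula. If $\chi_1^2+\chi_2^2=1$, then any form $\mathcal Q(f)=\int(\omega|f'|^2+V|f|^2)$ satisfies
\begin{equation}\label{ims}
\mathcal Q(f)=\mathcal Q(\chi_1f)+\mathcal Q(\chi_2f)-\int\omega\,(\chi_1'^2+\chi_2'^2)|f|^2 .
\end{equation}

\begin{lemma}\label{weight}
Put $c_0=2\alpha_1/3$ and $c_1=1.3$. Let $\beta\in\{0,1\}$ and $0<c<c_\beta$. There is $\omega\in C^\infty(\R)$ such that:
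\begin{itemize}
\item[1.] $\omega'$ has compact support and $\omega(-\infty)>2>\omega(+\infty)$;
\item[2.] $\inf\omega>\beta$;
\item[3.] $\mathcal Q_\omega(f)\ge c\|f\|^2$ for all $f\in C_c^\infty(\R)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: an explicit weight.} For $s<\alpha_1$, let $\rho(s)=\Ai(-s)>0$ and $\kappa=-\rho'/\rho$. Then $\rho''=-s\rho$ and $\kappa'=\kappa^2+s$. Differentiation verifies that
\begin{equation}\label{moments}
\int_{-\infty}^s\rho^2=\rho^2\kappa',\qquad
\int_{-\infty}^s\sigma\rho(\sigma)^2d\sigma=\tfrac13\rho^2(s\kappa'+\kappa).
\end{equation}
Set $s_0=\alpha_1$ and $s_1=1.59$, and define $\tilde c_\beta$ by
\[
\int_{-\infty}^{s_\beta}(2s-\tilde c_\beta)\rho^2\,ds=0 .
\]
By \eqref{moments}, $\tilde c_0=c_0$ and $\tilde c_1=\frac23\big(s_1+\kappa(s_1)/\kappa'(s_1)\big)$. The power series of $\Ai$ gives
\begin{equation}\label{num}
\kappa(1.59)=0.857\ldots,\qquad -\kappa(-0.29)=0.874\ldots
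\end{equation}
In particular $\tilde c_1=1.305\ldots>c_1$.

Let $\omega_0$ be the continuous function equal to $\beta$ on $[s_\beta,\infty)$ and satisfying
\[
\omega_0'(s)=\frac2{\rho(s)^2}\int_{-\infty}^s(2\sigma-\tilde c_\beta)\rho(\sigma)^2d\sigma\qquad(s<s_\beta).
\]
The right side is negative, and it extends smoothly to $s=s_\beta$ with value $0$. So $\omega_0$ is $C^1$ and piecewise smooth, and $\omega_0\ge\beta$. If $\beta=0$, it vanishes to second order at $s_0$, so that $\omega_0\kappa\to0$ there. On $(-\infty,s_\beta)$ we have
\begin{equation}\label{ode}
\tfrac12\omega_0''-\kappa\omega_0'=2s-\tilde c_\beta .
\end{equation}

Expand $\int_{-\infty}^{s_\beta}\omega_0|f'+\kappa f|^2\ge0$, integrate by parts and use \eqref{ode}. This shows that the contribution of $(-\infty,s_\beta)$ to $\mathcal Q_{\omega_0}(f)$ is at least
\[
\tilde c_\beta\int_{-\infty}^{s_\beta}|f|^2-(\omega_0\kappa)(s_\beta)\,|f(s_\beta)|^2 .
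\]

If $\beta=0$, the boundary term vanishes. On $(s_0,\infty)$ the integrand is then $2s|f|^2\ge c_0|f|^2$.

If $\beta=1$, let $X(s)=-\kappa(c_1-s)$, which satisfies $X'-X^2+s=c_1$. Expanding $\int_{s_1}^\infty|f'+Xf|^2\ge0$ gives
\[
\int_{s_1}^\infty\big(|f'|^2+s|f|^2\big)\ge c_1\int_{s_1}^\infty|f|^2+X(s_1)|f(s_1)|^2 ,
\]
and $X(s_1)>\kappa(s_1)$ by \eqref{num}.

In both cases we obtain $\mathcal Q_{\omega_0}(f)\ge c_\beta\|f\|^2$.

\emph{Step 2: truncation.} By \eqref{moments}, $\omega_0$ differs by a constant from $(\frac43s-2\tilde c_\beta)\kappa$ on $(-\infty,s_\beta)$. As $s\to-\infty$ we have $\kappa=-|s|^{1/2}+O(|s|^{-1})$. Hence
\[
\omega_0\sim\tfrac43|s|^{3/2},\qquad\omega_0'=O(|s|^{1/2}),\qquad\omega_0''=O(|s|).
\]
Let $\eta$ be a smooth cut-off with values in $[0,1]$, equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$. For large $S$ put
\[
\omega_1(s)=\eta(s/S)\,\omega_0(s)+\big(1-\eta(s/S)\big)\,\omega_0(-S).
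\]
On $(-\infty,-S/2]$, the function $\omega_1$ is comparable to $S^{3/2}$ and $\omega_1''=O(S)$. So $(2-\omega_1)s-\frac12\omega_1''\ge c_\beta$ there.

Apply \eqref{ims} with $\chi_1$ supported in $[-S,\infty)$, $\chi_2$ supported in $(-\infty,-S/2]$, and $\chi_i'=O(1/S)$. With Step 1 this yields
\[
\mathcal Q_{\omega_1}(f)\ge\big(c_\beta-O(S^{-1/2})\big)\|f\|^2 .
\]

\emph{Step 3: strict inequalities and smoothing.} The form $\mathcal Q_\omega$ is affine in $\omega$, and equals $2\|f'\|^2$ when $\omega\equiv2$. Take $S$ large and $\varepsilon>0$ small. Then $\omega_2=(1-\varepsilon)\omega_1+2\varepsilon$ has properties 1 and 2, and for some $\delta>0$
\[
\mathcal Q_{\omega_2}(f)\ge(c+\delta)\|f\|^2+2\varepsilon\|f'\|^2 .
\]
Finally, smooth $\omega_2$ near $s_\beta$ by a perturbation that is small in $C^1$. After integrating the term $\omega''|f|^2$ by parts, we see that this changes the form by an arbitrarily small multiple of $\|f\|^2+\|f'\|^2$.
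\end{proof}

\subsection{The upper bounds}

Fix $0<c'<c<c_\beta$, and take $\omega$ from Lemma \ref{weight}. Introduce the scaling
\begin{equation}\label{scale}
h=(2/\nu)^{1/3},\qquad r=\nu e^{h^2s/2},\qquad e_h(s)=e^{lh^2s},\qquad m=\mu/\nu\ge1 .
\end{equation}
We shall verify \eqref{oned}, for small $h$, with
\[
W=\frac l\nu\,w(s),\qquad w=2-\frac{2-\omega}l,\qquad\gamma=\frac l\nu\,(2-c'h^2).
\]
In what follows, constants depend only on $l$, $\omega$ and $c'$. In particular they do not depend on $m$. Norms and derivatives refer to the variable $s$.

\emph{Step 1: the coefficients.} Write
\[
\nu^{-2l}P_\mu(\nu\sigma)=\sum_{i=0}^la_i\sigma^{2i},\qquad
\nu^{-2l}Q_\mu^\beta(\nu\sigma)=\frac l\nu\sum_{i=0}^lb_i\sigma^{2i}.
\]
The coefficient of $\tau^{2i}$ in $P_\mu(\tau)$ is a polynomial in $\mu$ with leading term $\binom li\mu^{2l-2i}$. Since $1/\nu=h^3/2$, it follows that
\begin{equation}\label{coef}
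\begin{aligned}
a_i&=\binom lim^{2l-2i}\big(1+O(h^3)\big),\\
b_i&=\binom lim^{2l-2i}\Big(\frac{2(l-i)}l\,m^{\beta-2}+O(h^3)\Big).
\end{aligned}
\end{equation}
Under \eqref{scale}, $D$ becomes $-i\nu h\,d/ds$. So \eqref{oned} is equivalent to $\mathcal I\ge0$, where
\[
\mathcal I=\sum_{i=0}^lh^{2i}\Big(\int(wa_i-b_i)|F^{(i)}|^2+a_iR_i\Big)+\int(2-w-c'h^2)\,e_h|F|^2
\]
and
\[
R_i=\re\int(wF)^{(i)}\,\overline{F^{(i)}}-\int w|F^{(i)}|^2 .
\]

\emph{Step 2: the main terms.} By \eqref{coef},
\[
wa_i-b_i=\binom li\frac{m^{2l-2i}}l\Big(\omega-2+2l-2(l-i)m^{\beta-2}+O(h^3)\Big).
\]
For $i\ge1$ this gives
\begin{equation}\label{high}
wa_i-b_i\ge\binom li\frac{m^{2l-2i}}l\,(\omega-Ch^3).
\end{equation}
For $i=0$ we use the arithmetic--geometric mean inequality in the form
\[
2l\,m^{2l-2+\beta}\le(2l-2+\beta)\,m^{2l}+2-\beta .
\]
With $\varepsilon=\inf\omega-\beta>0$, it gives
\begin{equation}\label{zero}
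l\,(wa_0-b_0)\ge\omega-2+\varepsilon(m^{2l}-1)-Ch^3m^{2l}.
\end{equation}

\emph{Step 3: the remainders.} We have $R_0=0$ and $R_1=-\frac1{2l}\int\omega''|F|^2$. Therefore
\[
h^2a_1R_1\ge-\frac{h^2}2\int\omega''|F|^2-Ch^2(m^{2l}-1+h^3)\|F\|^2 .
\]
For $i\ge2$, Leibniz' rule and one integration by parts give $|R_i|\le C\sum_{j<i}\|F^{(j)}\|^2$. Hence
\[
\sum_{i\ge2}h^{2i}a_i|R_i|\le Ch^2\sum_{j=1}^{l-1}h^{2j}m^{2l-2j}\|F^{(j)}\|^2+Ch^4m^{2l}\|F\|^2 .
\]
For small $h$, the terms with $j\ge2$ are absorbed by \eqref{high}, and the term $j=1$ costs a factor $1-Ch^2$. All the errors proportional to $m^{2l}-1$ are absorbed by \eqref{zero}. Since $2-w=(2-\omega)/l$, we are left with
\begin{equation}\label{last}
h^{-2}\mathcal I\ge(1-Ch^2)\int\omega|F'|^2+\int V_h|F|^2 ,
\end{equation}
where
\[
V_h=(2-\omega)\frac{e_h-1}{lh^2}-\tfrac12\omega''-c'e_h-Ch .
\]
The right side of \eqref{last} no longer depends on $\mu$.

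\emph{Step 4: the limit $h\to0$.} Choose $R$ so large that $\omega'=0$ outside $[-R,R]$. Then
\begin{align*}
V_h&\ge\big(2-\omega(+\infty)-c'lh^2\big)R-c'-Ch&&\text{for }s\ge R,\\
V_h&\ge\big(\omega(-\infty)-2\big)\frac{1-e^{-lh^2R}}{lh^2}-c'-Ch&&\text{for }s\le-R .
\end{align*}
So $V_h\ge1$ on $\{|s|\ge R\}$ if $R$ is large and $h$ is then taken small. On $[-2R,2R]$, the potential $V_h$ converges uniformly to $(2-\omega)s-\frac12\omega''-c'$.

Apply \eqref{ims} with $\chi_1$ supported in $[-2R,2R]$, $\chi_2$ supported in $\{|s|\ge R\}$, and $\chi_i'=O(1/R)$. By Lemma \ref{weight}, the right side of \eqref{last} is at least
\[
\big(\min\{1,c-c'\}-CR^{-2}-o(1)\big)\|F\|^2\qquad(h\to0),
\]
where $C$ does not depend on $R$. Choosing first $R$ large and then $h$ small gives $\mathcal I\ge0$. This proves \eqref{oned}.

\emph{Conclusion.} We have $\gamma=lh^3-\frac12c'lh^5$, $\|W\|_\infty^2=O(h^6)$ and $h^3=4/n+O(n^{-2})$. Proposition \ref{reduction} therefore gives
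\[
\frac{\lambda_{k+1}}{\lambda_k}\le1+\frac{4l}n-\frac{c'l}2\Big(\frac4n\Big)^{5/3}+O(n^{-2}),
\]
uniformly in $\Omega$, for every $k$ if $\beta=1$ and for $k=1$ if $\beta=0$. Now let $c'\uparrow c_\beta$. As $c_1/2=0.65$ and $c_0/2=\alpha_1/3$, we obtain the upper bound for $K_l(n)$ in Theorem \ref{main} and the upper bound in Theorem \ref{first}. \qed

\begin{remark}
\begin{itemize}
\item The upper bounds remain true for $(-\Delta)^l+V$, with $V\ge0$ bounded. Indeed, $V$ cancels from $q(U_y\psi)-q(\psi)$, and $W\ge0$.
\item The difference between $0.65$ and $\alpha_1/3$ comes from the condition $\omega>1$. It is needed in \eqref{zero} because, for $k\ge2$, the vortex may raise the degree of every spherical harmonic present in $\psi$.
\item In even dimension, the first two Landau levels of an isotropic constant magnetic field have ratio exactly $1+4/n$. This suggests that the commutation of the partial derivatives, used here through $\mathcal D^2=\Delta$, is essential. Our proof does not apply to the Kohn Laplacian considered in \cite{IM}.
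\end{itemize}
\end{remark}

\section{Application to the ball}\label{ball}

The two theorems will be complete once we prove the following.

\begin{proposition}
For a ball in $\R^n$, as $n\to\infty$,
\[
\frac{\lambda_2}{\lambda_1}\ge1+\frac{4l}n-l\Big(\frac{\alpha_1}3+o(1)\Big)\Big(\frac4n\Big)^{5/3}.
\]
\end{proposition}

\begin{proof}
Take the ball of radius $\nu$, which is $\{s<0\}$ in the variable \eqref{scale}. By \eqref{mellin}, the eigenvalues attached to harmonics of degree $\mu-\nu$ are the min--max values $\Lambda_1(\mu)\le\Lambda_2(\mu)\le\cdots$ of the quotient
\[
\frac{\mathcal N_\mu(F)}{\int e_h|F|^2},\qquad\mathcal N_\mu(F)=\sum_{i=0}^la_ih^{2i}\|F^{(i)}\|^2,\qquad F\in H^l_0(-\infty,0).
\]
They are nondecreasing in $\mu$. So $\lambda_1=\Lambda_1(\nu)$ and $\lambda_2=\min\{\Lambda_2(\nu),\Lambda_1(\nu+1)\}$.

Put
\[
v_h=\frac{1-e_h}{lh^2},\qquad\mathcal R(F)=\frac1l\sum_{i\ge2}\binom lih^{2i-2}\|F^{(i)}\|^2 .
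\]
For $\mu=\nu$ and $\mu=\nu+1$, formula \eqref{coef} gives
\begin{equation}\label{N}
\mathcal N_\mu(F)=\big(1+O(h^3)\big)\Big[\int e_h|F|^2+lh^2\Big(\|F'\|^2+\int v_h|F|^2+\mathcal R(F)\Big)\Big].
\end{equation}
As $h\downarrow0$, $v_h$ increases to $|s|$. By monotone convergence of forms, for each $\delta>0$ the first two Dirichlet min--max values of $-\delta\,d^2/ds^2+v_h$ on the half-line tend to $\delta^{1/3}\alpha_1$ and $\delta^{1/3}\alpha_2$. It follows that
\[
\Lambda_j(\mu)=1+lh^2\big(\alpha_j+o(1)\big)\qquad(j=1,2;\ \mu=\nu,\nu+1).
\]
Here the lower bound uses $e_h\le1$ and $\mathcal R\ge0$ in \eqref{N}, and the upper bound uses fixed trial functions in $C_c^\infty(-\infty,0)$. In particular $\lambda_2=\Lambda_1(\nu+1)$ for large $n$.

Let $F$ be a minimizer for $\Lambda_1(\nu+1)$ with $\|F\|=1$, and put $T=\|F'\|^2$. For fixed $0<\delta<1$,
\[
T+\int v_h|F|^2+\mathcal R(F)\le\alpha_1+o(1),\qquad
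\delta T+\int v_h|F|^2\ge\delta^{1/3}\alpha_1-o(1).
\]
Subtract the second inequality from the first, divide by $1-\delta$, and let $\delta\uparrow1$ after $h\to0$. This gives
\[
T+l\,\mathcal R(F)\le\frac{\alpha_1}3+o(1).
\]

Now use $F$ as a trial function for $\Lambda_1(\nu)$. We apply \eqref{coef} with $\beta=1$ and $m=1$, and note that every $b_i$ is nonnegative. Then
\begin{align*}
\frac{\lambda_2}{\lambda_1}-1&\ge\frac{\mathcal N_{\nu+1}(F)-\mathcal N_\nu(F)}{\mathcal N_\nu(F)}
\ge\frac l\nu\cdot\frac{2+2(l-1)h^2T+O(h^3)}{1+lh^2\big(T+\mathcal R(F)\big)+O(h^3)}\\
&=lh^3\Big(1-h^2\big(T+l\,\mathcal R(F)\big)+O(h^3)\Big).
\end{align*}
Since $h^3=4/n+O(n^{-2})$, the proposition follows.
\end{proof}

\end{document}
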